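\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}{Definition}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ctr}{\mathrm{ctr}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Q}{\mathcal{Q}}

\title{A Fast Distributed 1.476-Approximation\\ for Weighted Tree Augmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the weighted \emph{tree augmentation problem (TAP)} we are given a weighted graph $G$ and a spanning tree $T$, and we look for the lightest set of edges whose addition makes $T$ 2-edge-connected.

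In the CONGEST model, Censor-Hillel and Dory [OPODIS 2017] gave a 2-approximation in $O(h)$ rounds, where $h$ is the height of $T$. Dory and Ghaffari [PODC 2019] gave a $(4+\eps)$-approximation in $\tO(D+\sqrt n)$ rounds, where $n$ is the number of vertices and $D$ is the diameter. The best known sequential ratio is $1.49$ [Cohen-Addad et al., 2026].

We give a randomized distributed $1.476$-approximation that takes $\tO(\min\{h,D+\sqrt n\})$ rounds, which is optimal up to polylogarithmic factors. On a single processor the algorithm runs in near-linear time, so it also improves the best sequential ratio. One ingredient is a reduction, with a loss of $1+\eps$, from arbitrary weights to weights bounded by a constant. As an application, we get a $2.476$-approximation for the minimum weight 2-edge-connected spanning subgraph in $\tO(D+\sqrt n)$ rounds, where the previous ratio was $5+\eps$.
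\end{abstract}

\section{Introduction}

A spanning tree keeps a network connected only until one of its edges fails. The tree augmentation problem (TAP) asks for the cheapest protection against such a failure: given a 2-edge-connected graph $G$ and a spanning tree $T$, find a minimum weight set of non-tree edges that makes $T$ 2-edge-connected.

Censor-Hillel and Dory~\cite{CD} began the study of TAP in the CONGEST model. Their main result is a 2-approximation in $O(h)$ rounds, where $h$ is the height of $T$. This ratio equaled the best sequential one at the time. They also proved a lower bound of $\widetilde\Omega(D+\sqrt n)$ rounds. Dory and Ghaffari~\cite{DG} matched this round complexity, but with ratio $4+\eps$. Meanwhile, the sequential ratio dropped to $1.5+\eps$~\cite{TZ2} and then to $1.49$~\cite{CDKS}, through algorithms whose running times are polynomials of large degree. It is therefore natural to ask whether the optimal round complexity and the best sequential ratio can be achieved together. We show that they can, and that the ratio can be lowered further.

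\subsection{Our Contributions}

\subsubsection*{A distributed approximation algorithm for TAP}

\begin{theorem}\label{main}
There is a randomized CONGEST algorithm that, with high probability, computes a $1.476$-approximation for weighted TAP in $\tO(\min\{h,D+\sqrt n\})$ rounds. If $G$ excludes a fixed minor, $\tO(D)$ rounds suffice.
\end{theorem}

To our knowledge, no ratio below 2 was known within these round bounds, even for unweighted TAP. Unlike the algorithms of~\cite{CD,DG}, ours is randomized, and its hidden constants are very large.

\subsubsection*{A reduction to bounded weights}

Informally, an instance is \emph{$K$-wide} if its weights are integers not exceeding $K$ and its tree consists of subtrees with at most $K$ edges that share only the root (see Definition~\ref{def:wide}). We show that these instances are as hard to approximate as general ones.

\begin{theorem}\label{reduction}
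For every constant $\eps>0$ there is $K=2^{O(1/\eps^2)}$ such that an algorithm with expected ratio $\alpha$ for $K$-wide instances gives an algorithm with expected ratio $(1+\eps)\alpha$ for weighted TAP. The reduction makes $O(\log n)$ calls and takes $\tO(\min\{h,D+\sqrt n\})$ additional rounds.
\end{theorem}

\subsubsection*{Applications}

We obtain a $2.476$-approximation for the minimum weight 2-edge-connected spanning subgraph problem (2-ECSS) in $\tO(D+\sqrt n)$ rounds, and a sequential $1.476$-approximation for weighted TAP in $O(|E|\log^4 n)$ time.

\subsection{Technical overview of our algorithms}

\subsubsection*{Wide instances}

Call the small subtrees \emph{gadgets}. Suppose that an optimal solution spends $C$ on edges between gadgets and $I$ on edges inside gadgets. A matching computation finds a solution of weight $C+2I$, and solving every gadget separately gives $2C+I$. The better of the two is a $3/2$-approximation, as in~\cite{FGKS}.

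We replace the second bound by roughly $1.813\,C+1.104\,I$. The gadgets sample local solutions from a linear program and act in random order. A gadget may use an edge bought by an earlier gadget in place of some of its own. To make this worthwhile, the program admits an edge between gadgets only if it saves a large part of its weight at \emph{both} ends. This condition prevents the weight from concentrating on edges that are unlikely to be replaced.

\subsubsection*{General instances}

We process the edges in classes of increasing weight. For each class we cut $T$ into pieces in which any root-to-vertex path is cheap to cover, compared with the edges of later classes. If a piece has many leaves, then an edge of a later class passing through it makes little difference, and we send the piece to the algorithm for wide instances. If a piece has few leaves, we compress it to constant size and solve it exactly twice, with and without such an edge. The difference is passed on as a \emph{penalty} on one tree edge. Only exactly solved pieces create penalties, so the approximation loss does not accumulate over the classes.

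\medskip
\noindent\textbf{Roadmap:} Section~\ref{sec:wide} treats wide instances. Section~\ref{sec:general} gives the reduction and proves both theorems. Applications appear in Section~\ref{sec:app} and open questions in Section~\ref{sec:disc}.

\subsection{Related Work}

\subsubsection*{Sequential algorithms for TAP}

TAP is APX-hard~\cite{KKL}. The ratio 2 of Frederickson and J\'aJ\'a~\cite{FJ} for general weights was first improved by Traub and Zenklusen~\cite{TZ1,TZ2}. The $1.49$-approximation of Cohen-Addad, Drygala, Klein and Svensson~\cite{CDKS} rounds a strong linear program. For unit weights, Cecchetto, Traub and Zenklusen~\cite{CTZ} achieve $1.393$, and a recent preprint announces $4/3$~\cite{Kor}.

Section~\ref{sec:wide} builds on this line of work. Reductions to wide trees, for unit or bounded weights, appear in~\cite{Adj,GKZ,CTZ}. The bound $C+2I$ is due to Fiorini, Gro{\ss}, K\"onemann and Sanit\`a~\cite{FGKS}; we rederive it in a form suited to distributed computation. The idea of sampling gadget solutions independently and then removing redundant edges comes from~\cite{GKZ,CTZ}, and~\cite{CDKS} uses it for general weights. In particular, our ordering of edges along root paths is in the spirit of the stack analysis of~\cite{CTZ}. The restriction to profitable edges, and its use in Claim~\ref{spread}, are what give our ratio. The different treatment of pieces with many and few leaves in Section~\ref{sec:general} resembles the separation of dense and sparse regions for TSP in doubling metrics~\cite{BGK}.

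\subsubsection*{Related work in the distributed setting}

Table~\ref{tab} lists the distributed results for weighted TAP. Our matching subroutine combines an auction, analyzed as in Assadi, Liu and Tarjan~\cite{ALT}, with the random bipartitions of Lotker, Patt-Shamir and Pettie~\cite{LPP}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Ratio & Rounds & Type\\ \hline
Censor-Hillel and Dory~\cite{CD} & $2$ & $O(h)$ & deterministic\\
Dory~\cite{Dory} & $O(\log n)$ & $\tO(D+\sqrt n)$ & randomized\\
Dory and Ghaffari~\cite{DG} & $4+\eps$ & $\tO(D+\sqrt n)$ & deterministic\\
\textbf{This paper} & $1.476$ & $\tO(\min\{h,D+\sqrt n\})$ & randomized\\ \hline
Lower bound~\cite{CD} & any polynomial & $\widetilde\Omega(D+\sqrt n)$ & randomized\\ \hline
\end{tabular}
\caption{Weighted TAP in the CONGEST model.}\label{tab}
\end{table}

\subsection{Preliminaries}

\textbf{The problem.} The tree $T$ is rooted. Non-tree edges are called \emph{links}, and their weights $w$ are nonnegative integers of $O(\log n)$ bits. A link \emph{covers} the edges of the tree path between its endpoints. A set of links is a solution exactly when it covers all tree edges. We denote the optimal weight by $\OPT$.

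Every vertex is its own ancestor, and $x\wedge y$ is the lowest common ancestor of $x$ and $y$. A \emph{vertical} path $[u,v]$ joins a vertex $u$ to a descendant $v$. The \emph{apex} of a link $\{x,y\}$ is $x\wedge y$, and its \emph{legs} are $[x\wedge y,x]$ and $[x\wedge y,y]$. A vertex is \emph{below} a tree edge $e$ if its root path contains $e$. The set $T_e$ consists of $e$ and all edges below it. Two edges $e,e'$ are \emph{related} if $e\in T_{e'}$ or $e'\in T_e$.

\begin{observation}\label{two}
A link that covers an edge of $T_e$ has an endpoint below $e$. Hence it does so for at most two members $e$ of any set of pairwise unrelated edges.
\end{observation}

\noindent\textbf{The model.} In CONGEST, the vertices of $G$ communicate in synchronous rounds with $O(\log n)$ bits per edge per round. Each vertex knows its incident edges and its parent in $T$, and must learn which of its links are chosen.

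We measure our algorithms in \emph{steps}. A step is either one round, or the following operation. The tree $T$ is partitioned into vertex-disjoint subtrees, called \emph{parts}, and every vertex holds an $O(\log n)$-bit number. Every vertex then learns the sum, or the minimum, over its ancestors, or over its descendants, within its part.

\begin{lemma}[{Ghaffari and Zuzic~\cite[Lemma 16 and Theorem 17]{GZ}}]\label{steps}
A step takes $\tO(D+\sqrt n)$ rounds, and $\tO(D)$ rounds if $G$ excludes a fixed minor. Within the same bounds one can compute a heavy path decomposition of $T$, with labels from which the endpoints of each link learn the depth of its apex.
\end{lemma}

These tasks also take $\tO(h)$ rounds, by scanning $T$. A heavy path decomposition partitions the vertices into vertical paths so that every root path meets $O(\log n)$ of them.

\section{A 1.4759-approximation for Wide Instances}\label{sec:wide}

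\begin{definition}\label{def:wide}
A \emph{$K$-wide instance} consists of $N$ disjoint rooted trees, called \emph{gadgets}, each with between $1$ and $K$ edges. Every two vertices of a gadget are joined by an \emph{inner link}, which covers the path between them. A \emph{cross link} joins vertices of different gadgets and covers the root paths of both. Weights are integers in $[0,K]$, and cross links have positive weights. The goal is to cover all edges with minimum weight.
\end{definition}

Identifying the roots gives an instance of TAP. In the network, the gadgets are held by disjoint parts, and the vertices of a part know its gadget and inner links. Each cross link is known to the endpoints of an edge of $G$ between the two parts, and each edge holds $O(1)$ cross links. In this section, $O(\cdot)$ hides factors that depend on $K$ and $\eps$.

\begin{theorem}\label{wide}
For all constants $K$ and $\eps>0$, a solution of a $K$-wide instance with expected weight at most $1.4759\,\opt+\eps N$ can be found in $O(\log n)$ steps with high probability.
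\end{theorem}

We first lower the weight $w(u,v)$ of every inner link to the minimum weight of a set of links covering its path, and put $w(u,u)=0$. For this, a gadget only needs the lightest cross link at each of its vertices. The optimum does not change, and solutions translate back at no loss. Within one gadget, a cross link can now be replaced by an inner link that is not heavier.

We will use maximal matchings in graphs that have $O(1)$ vertices per gadget and $O(1)$ edges per link. Luby's algorithm~\cite{Luby} on the line graph needs only minima at vertices, so it finds one in $O(\log n)$ steps with high probability.

Fix an optimal solution. Let $C$ and $I$ be the weights of its cross links and its inner links.

\subsection{A Solution from a Matching}

We define a multigraph $H$ on the leaves of the gadgets and on additional \emph{slots}. A non-root vertex with $d\ge1$ children has $d-1$ slots, and a root with $d$ children has $d$ slots. Thus every gadget has as many slots as leaves. There are two kinds of edges.
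\begin{itemize}
\item A leaf $a$ is joined to every slot at every vertex $v$ of its gadget, at cost $w(a,a\wedge v)$.
\item For every cross link $\ell=\{x,y\}$, any leaves $a$ and $b$ in the gadgets of $x$ and $y$ are joined at cost $w(\ell)+w(a,a\wedge x)+w(b,b\wedge y)$.
\end{itemize}
A matching is \emph{full} if it matches all leaves.

\begin{lemma}\label{matching}
A full matching gives a solution whose weight is at most its cost. There is a full matching of cost at most $C+2I$.
\end{lemma}

\begin{proof}
Take the links that appear in the costs of the matching edges. Below any edge $e$ there are more leaves than slots. So some leaf below $e$ is matched to a slot that is not below $e$, or to another leaf. In both cases $e$ is covered.

For the second statement, we build a flow in each gadget from the optimal solution. Each leg is an upward arc carrying one unit, where the legs of a cross link are its two root paths. A tree edge covered $m$ times carries $m-1$ units downward. The net outflow is $1-d$ at a non-root vertex with $d$ children, and $-d$ at a root with $d$ children. The flow therefore contains paths from all leaves to distinct slots, and no two of them share a leg.

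On every path that uses a leg of a cross link, note the first such link. If a cross link is noted on two paths, match their leaves through it. Match every other leaf to the slot at the end of its path. A walk from a leaf $a$ to a vertex $v$ passes every edge of $[a\wedge v,a]$ upward, so its legs cover these edges. Hence each matching edge is paid for by the links on its paths, up to and including the noted one. Cross links are charged at most once and inner links at most twice.
\end{proof}

\begin{lemma}\label{auction}
A full matching of expected cost at most $C+2I+\eps N$ can be found in $O(\log n)$ steps.
\end{lemma}

\begin{proof}
Let $B=3K+1$ and $n_H=|V(H)|\le2KN$. The \emph{profit} of an edge is $B$ times its number of leaves, minus its cost. It lies in $[1,2B]$. Any matching extends to a full one through free slots, so it suffices to maximize profit up to an additive $\eps N$.

First consider a bipartite subgraph, with sides called bidders and items. Let $1/\eta$ be a large integer. Items have prices, initially $0$. The \emph{value} of a bidder is the maximum of $0$ and of profit minus price over its edges. A bidder is \emph{active} if it is unmatched and has positive value. In each iteration, we find a maximal matching among the edges that attain the values of active bidders. Each bidder in it takes its item from the previous holder, and the price of this item grows by $\eta$.

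In every iteration, each active bidder either raises a price or loses at least $\eta$ in value. Prices and values stay in $[0,2B]$, so within $O(B/\eta^2)$ iterations at most $\eta n_H$ bidders are active, and we stop. The profit of any matching is at most the sum of all values and prices. Items of positive price are matched, and on a matched edge, value plus price exceeds profit by at most $\eta$. So our matching is within $(2B+1)\eta n_H$ of the best one in the subgraph.

For $H$ itself we keep a matching $M$, initially empty. We 2-color the vertices uniformly, subject to the edges of $M$ being bichromatic, and replace $M$ by the result of the auction on the bichromatic edges. Let $t$ be a large constant. By deleting at most $n_H/t$ edges from an optimal matching, we get a matching $M^*$ such that every component of $M\triangle M^*$ has at most $t$ edges of $M^*$. Each component is an alternating path or cycle, so all its edges are bichromatic with probability at least $2^{-t}$. Exchanging $M$ along the profitable components that survive shows that a gap of $x$ from the optimum becomes, in expectation, at most
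\[
x-2^{-t}(x-2Bn_H/t)+(2B+1)\eta n_H .
\]
With $\eta=2^{-t}/t$, constantly many repetitions bring the expected gap below $6Bn_H/t$. This is at most $\eps N$ for large $t$.
\end{proof}

\subsection{A Linear Program}

Let $c=1.642$. A \emph{cone} is a pair $(a,x)$ of a gadget edge $a$, called its \emph{top}, and a vertex $x$ below $a$. Let $f(a)$ be the minimum weight of inner links covering $T_a$. Let $\kappa(a,x)$ be the minimum weight of inner links covering the edges of $T_a$ outside the root path of $x$. The \emph{saving} of the cone is $\sigma(a,x)=f(a)-\kappa(a,x)$. For every cross link $\ell$ at $x$,
\begin{equation}\label{eq:sigma}
0\le\sigma(a,x)\le w(\ell).
\end{equation}
A \emph{connection} $\lambda$ is a cross link $\ell=\{x,x'\}$ together with cones $(a,x)$ and $(a',x')$ such that
\begin{equation}\label{eq:profit}
\sigma(a,x)+\sigma(a',x')\ge c\,w(\ell).
\end{equation}
We write $w(\lambda)=w(\ell)$.

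Every gadget picks a random color from $\{1,\dots,\chi\}$, for a large constant $\chi$. The \emph{name} of an edge is the interval of preorder numbers, within its gadget, of the vertices below it. A \emph{port} of a gadget consists of one of its cones, a color and a name. The port of $\lambda$ in the gadget of $x$ consists of $(a,x)$, the color of the other gadget, and the name of $a'$. The number of ports of a gadget is bounded by a constant $\Pi$.

A \emph{configuration} is a set $S$ of ports of one gadget whose tops are pairwise unrelated, and in which ports of equal color have disjoint names. Let $J(S)$ be the minimum weight of inner links covering the edges that are unrelated to all tops of $S$. The cost of $S$ is
\[
I(S)=J(S)+\sum\nolimits_{p\in S}\kappa(p).
\]
We have $I(\emptyset)\le K^2$. Deleting a port with cone $(a,x)$ increases the cost by at most $K$, since one inner link covers the root path of $x$.

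A \emph{fractional solution} consists of numbers $y_\lambda\ge0$ and, for each gadget $g$, a distribution $\mu_g$ on its configurations. We require that the probability of each port equal its \emph{load}, which is the sum of $y_\lambda$ over the connections with this port. The \emph{value} of the solution is $c\,C(y)+I(\mu)$, where $C(y)=\sum_\lambda w(\lambda)y_\lambda$ and $I(\mu)=\sum_g\E_{S\sim\mu_g}I(S)$.

\begin{lemma}\label{relax}
In expectation over the colors, the minimum value is at most $cC+I+K^4N/\chi$.
\end{lemma}

\begin{proof}
Let $F$ be a solution minimizing $c$ times the weight of cross links plus the weight of inner links. Let $\ell=\{x,x'\}\in F$ be a cross link. In each of its two gadgets some edge is covered by $\ell$ alone, since otherwise we could replace $\ell$ by an inner link. Let $a$ and $a'$ be the topmost such edges.

Any other link of $F$ that covers an edge of $T_a$ does not cover $a$, so it is an inner link whose path lies in $T_a$. These links weigh at least $\kappa(a,x)$, and similarly for $a'$. If we remove all of them and $\ell$, and add optimal covers of $T_a$ and $T_{a'}$, we still have a solution. The minimality of $F$ now gives~\eqref{eq:profit}, so $\ell$ yields a connection.

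Within a gadget, the tops of different cross links are unrelated, because the link with the lower top would cover the other top. Edges unrelated to all tops are covered by the remaining inner links. So, apart from the condition on names, these connections form an integral solution of value at most $cC+I$. That condition can fail at a gadget only if two of its at most $K$ neighboring gadgets have the same color, which has probability at most $K^2/(2\chi)$. In this case we delete its connections, at a cost of at most $2K^2$.
\end{proof}

\begin{lemma}\label{solve}
A fractional solution whose value exceeds the minimum by at most $\eps N$ can be found in $O(\log n)$ steps.
\end{lemma}

\begin{proof}
Let $z_g(y)$ be the vector of loads at $g$, and let $\pi(\mu_g)$ be the vector of port probabilities. For a large constant $\Lambda$, define
\[
\phi_g(z)=\min_{\mu_g}\Big\{\E_{\mu_g} I(S)+\Lambda\|z-\pi(\mu_g)\|_2^2\Big\},\qquad
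\Phi(y)=c\,C(y)+\sum_g\phi_g(z_g(y)).
\]
The function $\phi_g$ is convex. If $\mu_g$ attains the minimum at $z$ and $q=2\Lambda(z-\pi(\mu_g))$, then $\phi_g(z+v)\le\phi_g(z)+q\cdot v+\Lambda\|v\|_2^2$ for all $v$. Hence $q$ is the gradient at $z$. A gadget finds it by solving a quadratic program of constant size.

Let $0<\delta<1$ and $\eta=\delta/(4\Lambda)$, and write $\partial_\lambda=\partial\Phi/\partial y_\lambda$. A connection is \emph{active} if $\partial_\lambda<-\delta$, or if $\partial_\lambda>\delta$ and $y_\lambda>0$. Starting from $y=0$, we repeatedly find a maximal matching of the gadgets by active connections. If it has at most $\delta N$ connections, we stop. Otherwise we change the variable of each matched connection by $\eta$ in the improving direction. Each change lowers $\Phi$ by at least $\delta\eta-2\Lambda\eta^2=\delta\eta/2$. As $0\le\Phi\le\Phi(0)\le K^2N$, there are $O(1)$ iterations.

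A variable grows only when $\partial_\lambda<0$, and then the loads of its two ports sum to less than $2$. So loads never exceed $3$, and $|\partial_\lambda|\le2K+12\Lambda$. Let $y^*$ belong to an optimal fractional solution, so that $\Phi(y^*)$ is at most the minimum value. At the end, every active connection touches one of at most $2\delta N$ gadgets, and $y+y^*$ has mass at most $4\Pi$ at each gadget. By convexity,
\[
\Phi(y)-\Phi(y^*)\le\sum_\lambda\partial_\lambda\,(y_\lambda-y^*_\lambda)\le4\Pi\delta N+8\Pi\delta N(2K+12\Lambda).
\]

It remains to make the loads equal to the probabilities. Since $\Phi\le K^2N$, Cauchy--Schwarz gives $\sum_g\|z_g-\pi(\mu_g)\|_1\le Z:=KN\sqrt{\Pi/\Lambda}$. Scale down the variables at overloaded ports, which removes mass at most $Z$. Now no port is overloaded, and the total deficit is at most $3Z$. Delete each underloaded port from the sampled configuration with the appropriate probability. This costs at most $3KZ$. The lemma follows by choosing first $\Lambda$ large and then $\delta$ small.
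\end{proof}

\subsection{Rounding the Linear Program}

Fix a fractional solution. For a gadget edge $a$, let $z(a)$ be the probability that $a$ is a top of the sampled configuration. Let $Z(a)$ be the sum of $z$ over the edges strictly above $a$, and assign to $a$ the interval $D_a=[Z(a),Z(a)+z(a))$. A configuration has at most one top on any root path. Hence the intervals along a root path are consecutive and lie in $[0,1]$. For each $s$, the edges $a$ with $s\in D_a$ are pairwise unrelated.

A \emph{token} at a gadget $g$ is a connection, with top $a$ in $g$, together with a \emph{position} $s\in D_a$. We write $w$, $\kappa$ and $\sigma$ for the weight of the connection and the two values of its cone in $g$. One token \emph{precedes} another if its top is equal to or above the other top and its position is smaller.

The algorithm uses a function $m:[0,1]\to[0,1]$, specified below. Every gadget $g$ acts as follows.\footnote{Rounding the random reals and probabilities to $O(\log n)$ bits changes the outcome with probability $1/\mathrm{poly}(n)$. The effect on the expected weight is absorbed in the term $\eps N$ of Theorem~\ref{wide}.}
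\begin{enumerate}
\item It draws a uniform \emph{time} in $[0,1]$ and a configuration from $\mu_g$. For each port in it, it draws a connection $\lambda$ with this port, with probability proportional to $y_\lambda$.
\item For each drawn connection it draws uniform positions at both ends. This creates an \emph{own} token at $g$ and an \emph{incoming} token at the other gadget. If the incoming token has position $s$, then $g$ \emph{marks} it with probability $m(s)$.
\item It buys the link of each own token, unless this token is preceded by a marked incoming token drawn by a gadget with an earlier time.
\item It covers optimally, by inner links, those of its edges that no bought link covers.
\end{enumerate}
The solution of Lemma~\ref{solve} has $O(1)$ connections with $y_\lambda>0$ at each gadget, so this takes $O(1)$ steps.

\subsubsection*{The marking probabilities}

Define
\[
u(s)=\begin{cases}\dfrac{13}{60(1-s)}&0\le s\le\frac7{20},\\[6pt] \frac9{20}-\frac s3&\frac7{20}\le s\le\frac35,\\[2pt] 0&s>\frac35,\end{cases}
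\qquad U(s)=\int_0^su(t)\,dt,\qquad \gamma=\int_0^1(1-t)u(t)\,dt.
\]
The function $(1-s)u(s)$ is nonincreasing and at most $13/60$. Direct integration gives
\begin{equation}\label{eq:numbers}
U(1)=\tfrac{13}{60}\ln\tfrac{20}{13}+\tfrac7{96}=0.16625\ldots<\tfrac16,\qquad
\gamma=\tfrac{91}{1200}+\tfrac{223}{5760}=0.11454\ldots.
\end{equation}
Let $q(s)=\sqrt{25/144-2U(s)/3}$. We set $m=u/q$ and $M(s)=\int_0^sm(t)\,dt$. Then $q'=-m/3$, and $q\ge1/4$ by~\eqref{eq:numbers}. Hence
\begin{equation}\label{eq:q}
q(s)=\tfrac5{12}-\tfrac13M(s)\qquad\text{and}\qquad M(1)\le\tfrac12 .
\end{equation}
We check that $m\le1$. On $[\frac7{20},\frac35]$ the functions $q^2$ and $u^2$ have the same derivative, and $q(\frac35)\ge\frac14=u(\frac35)$, so $q\ge u$ there. This extends to $[0,\frac7{20}]$, where $q$ decreases and $u$ increases.

\subsection{Approximation Ratio}

\begin{lemma}\label{round}
The rounded solution has expected weight at most $1.104\,(c\,C(y)+I(\mu))$.
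\end{lemma}

We analyze one gadget $g$. Let $\bar J=\E_{S\sim\mu_g}J(S)$. The \emph{intensity} of a random set of tokens is the measure that gives the expected number of its members in each set. The own tokens and the incoming tokens at $g$ have the same intensity $\nu$: a connection $\lambda$ with top $a$ has density $y_\lambda/z(a)$ on $D_a$. We use two properties.
\begin{enumerate}[(P1)]
\item Under $\nu$, the positions of tokens with top $a$ follow the Lebesgue measure on $D_a$. So the positions of the tokens that precede a given token at position $s$ follow the Lebesgue measure on $[0,s)$.
\item The own tokens have pairwise unrelated tops. So do the incoming tokens drawn by any one gadget, because their ports in that gadget all carry the color of $g$.
\end{enumerate}

An incoming token at $g$ is \emph{usable} if it is marked, it was drawn and bought by an earlier gadget, and no marked incoming token drawn by an earlier gadget precedes it. Usable tokens have pairwise unrelated tops almost surely. They are determined by the times and by the draws of other gadgets, so they are independent of the configuration and the own tokens of $g$.

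\begin{claim}
The usable tokens have intensity at least $u(s)\,\nu$.
\end{claim}

\begin{proof}
Condition on the draws of a gadget $g'$, and suppose that they include a marked token at $g$ with position $s$. Condition also on times $t'<t$ for $g'$ and $g$. The token can fail to be usable in two ways.

First, $g'$ may not buy it. This requires a marked token that precedes the matching own token at $g'$ and is drawn by a gadget with time below $t'$, hence by neither $g$ nor $g'$. By (P1), the expected number of such tokens is at most $t'M(1)$. Second, it may be preceded at $g$ by a marked token drawn by a gadget with time below $t$. By (P2) this gadget is not $g'$, so the expected number of such tokens is at most $tM(s)$. By~\eqref{eq:q}, the density of usable tokens with respect to $\nu$ is therefore at least
\[
m(s)\iint_{t'<t}\big(1-t'M(1)-tM(s)\big)\,dt'\,dt=m(s)\Big(\frac12-\frac{M(1)}6-\frac{M(s)}3\Big)\ge m(s)q(s)=u(s).\qedhere
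\]
\end{proof}

For the analysis, we discard usable tokens independently so that the remaining ones, called \emph{useful}, have intensity exactly $u(s)\,\nu$.

\begin{claim}\label{pay}
The expected weight bought by $g$ is at most
$\bar J+\int\big[(w+\kappa)(1-U(s))+\kappa\,(1-s)u(s)\big]\,d\nu$.
\end{claim}

\begin{proof}
Let $S$ be the configuration of $g$. Let $S'$ consist of the own tokens that no useful token precedes, and the useful tokens that no own token precedes. By (P2), every own token outside $S'$ is preceded by a useful token in $S'$. Hence an edge related to a top of $S$ is also related to a top of $S'$. So $g$ is covered by the links defining $J(S)$, together with the cross link and the links defining $\kappa$ for each token of $S'$.

The cross links of useful tokens are bought by other gadgets. Every cross link bought by $g$ belongs to an own token in $S'$, and for the other own tokens in $S'$ we can use inner links. So $g$ pays at most $J(S)$, plus $w+\kappa$ per own token in $S'$, plus $\kappa$ per useful token in $S'$. By independence and (P1), an own token at position $s$ lies in $S'$ with probability $1-U(s)$, and a useful one with probability $1-s$.
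\end{proof}

Claim~\ref{pay} gives little for tokens with small positions. The next claim limits how much saving such tokens can carry.

\begin{claim}\label{spread}
For every $s\in[0,1)$,
\[
(1-s)\sum_{a:\,s\in D_a}f(a)\le2\bar J+\int_{\text{positions}\,\ge s}(w+\kappa)\,d\nu .
\]
\end{claim}

\begin{proof}
Let $s\in D_a$. With probability $1-s$, no own token with top at or above $a$ has a position below $s$. In this event no own top is strictly above $a$, and all own tokens with top in $T_a$ have positions at least $s$. These tokens and the links defining $J(S)$ cover $T_a$. Thus $f(a)$ is at most the sum of $w+\kappa$ over these tokens, plus the weight of the links of $J(S)$ that cover an edge of $T_a$. Take expectations and sum over $a$. The edges $a$ are pairwise unrelated, so each token is counted at most once and, by Observation~\ref{two}, each link at most twice.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{round}]
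Let $\psi(s)$ be the average of $(1-t)u(t)$ over $t\in[s,1]$, and let $\Gamma(s)=\int_0^s\frac{\psi(t)}{1-t}\,dt$. By monotonicity, $0\le\psi\le\psi(0)=\gamma$. Since $\psi'=\psi/(1-s)-u$, we have $U+\psi-\Gamma=\gamma$ everywhere.

Multiply Claim~\ref{spread} by $\psi(s)/(1-s)$ and integrate over $s$. Using (P1) and $f=\sigma+\kappa$, we get
\[
0\le2\Gamma(1)\bar J+\int\big[\Gamma(s)(w+\kappa)-\psi(s)(\sigma+\kappa)\big]\,d\nu .
\]
Adding this to Claim~\ref{pay} bounds the expected payment of $g$ by
\[
(1+2\Gamma(1))\bar J+\int\Big[w-(\gamma-\psi)w-\psi\sigma+\kappa\big(1-\gamma+(1-s)u\big)\Big]\,d\nu .
\]
By~\eqref{eq:sigma}, $(\gamma-\psi)w+\psi\sigma\ge\gamma\sigma$. By~\eqref{eq:numbers}, both $2\Gamma(1)=2(U(1)-\gamma)$ and $13/60-\gamma$ are less than $0.104$. So the payment is at most
\[
1.104\,\E_{S\sim\mu_g}I(S)+\int(w-\gamma\sigma)\,d\nu .
\]
Sum over the gadgets. Every connection appears at its two ends, so by~\eqref{eq:profit} the integrals add up to at most $(2-\gamma c)\,C(y)$. Finally, $2-\gamma c<1.812<1.104\,c$.
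\end{proof}

\begin{proof}[Proof of Theorem~\ref{wide}]
We compute both solutions and return the lighter one. By Lemmas~\ref{matching}--\ref{round}, up to an arbitrarily small multiple of $N$, its expected weight is at most
\[
0.415\,(C+2I)+0.585\cdot1.104\,(1.642\,C+I)\le1.4755\,C+1.4759\,I.\qedhere
\]
\end{proof}

\section{A 1.476-approximation for Weighted TAP in $\tO(D+\sqrt n)$ rounds}\label{sec:general}

A \emph{penalized instance} consists of the tree $T$, a set of weighted links, and a penalty $p(e)\in[0,\infty]$ for each tree edge. Any set of links is a solution. Its cost is its weight plus the penalties of the edges it leaves uncovered.

Let $k\ge3$ be a large integer, and let $R=2^{k^2}$ and $\Delta=4(k+2)R$. Until Section~\ref{sec:time}, the constants in $O(\cdot)$ do not depend on $k$. The root draws $\xi$ uniformly from $\{1,\dots,k^2\}$, and we set $\theta_j=2^{-\xi}R^j$.

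We build penalized instances $\I_0,\I_1,\dots$. The weights $w_j$ of $\I_j$ are positive multiples of $\theta_j$, and its penalties are $p_j$. The instance $\I_0$ has all links of positive weight. We set $p_0(e)=0$ if a link of weight zero covers $e$, and $p_0(e)=\infty$ otherwise. So $\I_0$ is equivalent to the input.

\emph{Level} $j$ turns $\I_j$ into the next instance $\I_{j+1}$ and a wide instance $W_j$. We stop at the first instance $\I_{j^*}$ that has no links. Then we solve the wide instances and translate the solutions back through the levels.

Sections~\ref{sec:cut}--\ref{sec:corr} describe one level. There we measure costs in units of $\theta_j$, and write $w,p$ for $w_j,p_j$. A link is \emph{light} if its weight is at most $R$, and \emph{heavy} otherwise.

\subsection{Breaking $T$ into Pieces}\label{sec:cut}

For a vertical path $Q$, let $\spn(Q)$ be the minimum of $\lceil p(Q)\rceil$ and of the weights of the light links that cover all of $Q$. Let $d(Q)$ be the minimum of $\sum_i\spn(Q_i)$ over partitions of $Q$ into subpaths, and write $d(u,v)=d([u,v])$. This \emph{distance} is integral or infinite. It is subadditive, and it does not grow when we pass to a subpath.

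Light links and penalties can cover $Q$ at cost at most $d(Q)$. Conversely, if they cover $Q$ at cost $z$, then
\begin{equation}\label{eq:d}
d(Q)\le2z+1,
\end{equation}
since at most $z$ links are used and they leave at most $z+1$ uncovered subpaths. An edge $e$ is \emph{hard} if $d(e)>R$, that is, if $p(e)>R$ and no light link covers it.

\begin{lemma}\label{centers}
There is a set of \emph{centers}, containing the root, such that any two centers on a vertical path are at distance more than $R$, and $d(\ctr(v),v)\le3R$ for every $v$. Here $\ctr(v)$ is the lowest center among the ancestors of $v$.
\end{lemma}

\begin{proof}
Process the paths of a heavy path decomposition from the root downward, in $O(\log n)$ phases, after breaking them at hard edges. On a path of the current phase, the vertices at distance more than $R$ from all ancestors chosen so far form a suffix $H$. Number its vertices $0,1,\dots$ from the top, and make vertex $0$ a center. Then, for $i=\lceil\log n\rceil,\dots,0$, every vertex whose number is an odd multiple of $2^i$ becomes a center if $H$ has no center within distance $R$ of it.

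Suppose that two vertices $u,v$ of $H$ join at the same time and $d(u,v)\le R$. Some vertex $x$ between them was processed earlier, so an earlier center of $H$ is within distance $R$ of $x$. Whether this center is above $u$, between $u$ and $v$, or below $v$, it is within distance $R$ of $u$ or $v$. This is a contradiction, so the centers are separated.

A vertex of the path outside $H$ has $d(\ctr(v),v)\le R$. Let $v\in H$ have $d(\ctr(v),v)>R$, and let $v'$ be the first vertex on $[\ctr(v),v]$ at distance more than $R$ from $\ctr(v)$. Since $v'$ did not join, there is a center below it on $H$ within distance $R$, and this center is also below $v$. So $d(v',v)\le R$. The edge above $v'$ is not hard, and hence $d(\ctr(v),v)\le3R$.
\end{proof}

An edge is \emph{tall} if a hard edge lies below it, or if some vertical path of vertices below it contains $k+1$ centers. The root draws $\rho$ uniformly from $\{0,\dots,R-1\}$, independently for each level. We \emph{cut} every hard edge, and every tall edge from a vertex $u$ to a child $v$ such that
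\begin{equation}\label{eq:cut}
d(\ctr(u),u)\le\rho<d(\ctr(u),v).
\end{equation}
The remaining components of $T$ are the \emph{pieces}. An \emph{exit} of a piece is a cut edge whose upper end is in the piece. The \emph{spine} of an exit is the path from the root of the piece to this upper end. A cut edge is \emph{lowest} if no cut edge lies below it.

\begin{lemma}\label{pieces}
The pieces have the following properties.
\begin{enumerate}[(a)]
\item A light link $\ell$ covers at most $4w(\ell)/R$ cut edges in expectation.
\item Every spine has $d\le8R$, and every vertical path in a piece has $d\le\Delta$.
\item If a lowest cut edge is not hard, then covering the piece below it by light links and penalties costs at least $kR/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A leg of $\ell$ contains no hard edge and at most one center. So it splits into at most two subpaths, on each of which $\ctr(u)$ in~\eqref{eq:cut} is a fixed center. Along such a subpath the distance from this center grows by at most $w(\ell)$, which gives at most $w(\ell)/R$ cut edges in expectation.

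(b) A vertical path in a piece that contains $m$ centers splits at the centers into at most $m+1$ subpaths, each with $d\le3R+R$. Between two consecutive centers some edge satisfies~\eqref{eq:cut}. This edge was not cut, so it is not tall. Hence $m\le k+1$. All edges above a cut edge are tall, so on a spine $m\le1$.

(c) The piece contains a vertical path with $k+1$ centers. By~\eqref{eq:d}, each of the $k$ subpaths between consecutive centers costs at least $R/2$ to cover. A light link cannot cover a whole subpath, so it meets at most two of them.
\end{proof}

\subsection{Building $W_j$ and $\I_{j+1}$ from $\I_j$}

A \emph{tip} of a piece $P$ is an edge of $P$ with positive penalty that has no such edge of $P$ below it. Let $t(P)$ be the number of tips. A piece is a \emph{relay} if it has exactly one exit and $t(P)\le\Delta$. All other pieces are \emph{final}.

\paragraph{Cores and regions.}
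The \emph{core} of a final piece $P$ consists of its edges $e$ for which $T_e$ contains more than $\Delta$ tips of $P$. It splits into at most $t(P)/\Delta$ vertical paths. We cover each such path $Q$ at cost $d(Q)$, so the core costs at most $t(P)$.

For each topmost edge $e$ of a final piece $P$ such that $T_e$ contains between $1$ and $\Delta$ tips of $P$, the subtree $T_e\cap P$ is a \emph{region}, rooted at the upper end of $e$. Every relay is a single region. Each edge of positive penalty inside a piece lies in a core or in a region.

\paragraph{Gadgets.}
The \emph{skeleton} of a region is the smallest subtree containing its root, its tips and, in a relay, the spine. Its \emph{terminals} are its root, its leaves, its vertices with several children and, in a relay, the lower end of the spine. The terminals divide the skeleton into \emph{segments}. Replacing each segment by an edge gives the \emph{gadget} of the region.

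The inner link between terminals $s$ and $t$ gets the smallest of the following weights:
\begin{enumerate}[(i)]
\item $d(s\wedge t,s)+d(s\wedge t,t)$;
\item $w(\ell)+d(x\wedge s,s)+d(y\wedge t,t)$, for any light link $\ell=\{x,y\}$ with both ends in the region whose apex is an ancestor of both $s$ and $t$;
\item in a relay only, the total penalty of the path between $s$ and $t$.
\end{enumerate}
Suppose that a light link $\{x,y\}$ has both ends in one final piece, below the top edges of two different regions. Then it gives a cross link, with the weight in (ii), for every pair of terminals $s,t$ of these regions. Every inner or cross link stands for a way to cover its segments by light links and penalties, at a cost not exceeding its weight.

\paragraph{The wide instance.}
The instance $W_j$ consists of the gadgets of all final pieces. By Lemma~\ref{pieces}(b), it is $3\Delta$-wide. Every gadget has a segment containing a tip, and a link covering this segment has weight at least $1$. Hence
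\begin{equation}\label{eq:count}
\text{the number of gadgets of $W_j$ is at most }2\,\opt(W_j).
\end{equation}

\paragraph{The next instance.}
For a relay $P$, let $b'(P)$ be the minimum weight of inner links covering its gadget. Let $b(P)$ be the same minimum when the spine need not be covered. Then $0\le b'(P)-b(P)\le8R$. For a cut edge $e$, let $\bar p(e)$ be the minimum of $p(e)$ and of the weights of the light links covering $e$.

The links of $\I_{j+1}$ are the heavy links, with weights $w_{j+1}(\ell)=R\,(\lceil w(\ell)/R\rceil+8)$. Its penalties are
\[
p_{j+1}(e)=\begin{cases}\bar p(e)+b'(P)-b(P)&\text{if $e$ is the exit of a relay $P$,}\\ \bar p(e)&\text{if $e$ is any other cut edge,}\\ 0&\text{otherwise.}\end{cases}
\]
Let $B_j$ be the sum of $b(P)$ over the relays, and let $Z_j$ be the total cost of the cores.

\subsection{The Correspondence between the Instances}\label{sec:corr}

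\begin{lemma}\label{expand}
A solution $F$ of $\I_{j+1}$ of cost $x$ and a solution of $W_j$ of weight $y$ give a solution of $\I_j$ of cost at most $x+y+B_j+Z_j$.
\end{lemma}

\begin{proof}
We take $F$, cover the final pieces at cost $y+Z_j$, and pay $\bar p(e)$ for every cut edge $e$ that $F$ does not cover. Consider a relay $P$. If $F$ does not cover its exit, we cover $P$ at cost $b'(P)$, and the excess over $b(P)$ is included in the penalty of the exit. If some $\ell\in F$ covers the exit, we use the solution of cost $b(P)$. Then $\ell$ covers the spine, unless its apex is in $P$. In that case we cover the spine at cost at most $8R$. This happens at most once per link, and $w_{j+1}(\ell)\ge w(\ell)+8R$.
\end{proof}

In the other direction, little is lost by using only links between terminals.

\begin{lemma}\label{compress}
Let $P$ be a piece, $F$ a set of light links with both ends in $P$, and $\Q$ a collection of vertical paths in $P$. Let $z$ be $w(F)+\sum_{Q\in\Q}d(Q)$ plus the penalties of the edges of $P$ covered by neither. Then the gadgets of $P$ can be covered with weight at most $z+4(|F|+|\Q|)$, plus $2t(P)$ if $P$ is final. For a relay, this also holds when the spine is regarded as already covered, both in $z$ and in the gadget.
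\end{lemma}

\begin{proof}
Intersect the paths of $F$ and $\Q$ with the skeletons. Each nonempty intersection is a single vertical path or a \emph{pair} of vertical paths. A pair comes from a link as in (ii), or from a link between two regions, and both of its members start at terminals. Call all these vertical paths \emph{items}.

A segment that no item meets gets its own inner link. In a relay this costs at most its penalty, by (iii). In a final piece it costs at most $1$ more, by (i), and there are at most $2t(P)$ segments. In every other segment, we make each maximal uncovered subpath an item too. Each of these touches an end of an earlier item, so there are at most $4(|F|+|\Q|)$ of them, and for each of them $d\le p+1$.

In each of these segments, choose a minimal cover by items and order it from the top. Call each item of this cover the \emph{successor} of the previous one. An item that is not first has its upper end in the interior of the segment. An item that is not last has its lower end there. So, over all segments, an item has at most one successor and at most one predecessor, and members of pairs have no predecessor. The items thus form disjoint chains. The union of a chain is a vertical path, and each of these segments lies in the union of one chain.

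If a chain does not start with a member of a pair, take the inner link between its highest and lowest terminals, when they exist and differ. By (i), this costs at most the sum of $d$ over the chain. For the two chains that start with the pair of a link $\ell=\{x,y\}$, take the link between their lowest terminals $s$ and $t$. The later items of these chains cover $[x\wedge s,s]$ and $[y\wedge t,t]$. By (ii), the cost is at most $w(\ell)$ plus the sum of $d$ over these later items.

The spine is a union of segments, so for the last statement we simply skip them.
\end{proof}

\subsection{Approximation Ratio}

We return to the original units. Fix an optimal solution of the input. Let $F_j$ be the set of its links that are present in $\I_j$, and let $V_j$ be the cost of $F_j$ in $\I_j$. Then $V_0=\OPT$. We also define:
\begin{itemize}
\item $Y_j=\opt(W_j)+Z_j$.
\item $X_j$, the sum over the light links $\ell\in F_j$ of $w_j(\ell)$ times the number of cut edges that $\ell$ covers at level $j$.
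\item $N_{j+1}$, the number of lowest cut edges at level $j$, and $N_0=2|F_0|$.
\end{itemize}
Any set of pairwise unrelated edges with positive $p_j$ has at most $N_j$ members. For $j=0$ this follows from Observation~\ref{two}, and for $j>0$ all such edges were cut at the previous level.

We first bound the loss in one level.

\begin{lemma}\label{level}
$V_{j+1}+B_j+Y_j\le V_j+O\big(X_j+\theta_j(|F_j|+N_j)+\theta_{j+1}(k|F_{j+1}|+N_{j+1})\big)$.
\end{lemma}

\begin{proof}
We work in units of $\theta_j$ and start by counting. If some edge is cut, the pieces form a tree with $N_{j+1}$ leaves. So at most $2N_{j+1}$ pieces have no exit or several exits, and the latter have at most $2N_{j+1}$ exits in total. Next, consider the subtree spanned by the root and the edges of positive penalty. It has at most $N_j$ leaves. Summing the number of children minus one over its internal vertices gives $\sum_P\max\{t(P)-1,0\}\le N_j$. A final piece with one tip has no exit or several exits. Together,
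\[
\sum\nolimits_{P\text{ final}}t(P)=O(N_j+N_{j+1}).
\]
This also holds if nothing is cut, since then the only piece has at most $N_j$ tips. In particular, $Z_j=O(N_j+N_{j+1})$.

Now we distribute $F_j$ among the pieces. A light link that covers no cut edge stays in its piece. We create three kinds of vertical paths.
\begin{enumerate}
\item A light link $\ell$ that covers $m\ge1$ cut edges is split into these edges and at most $m+2$ vertical paths inside pieces. Each part has $d\le w(\ell)$, so the total cost is $O(X_j)$.
\item For each endpoint of a heavy link of $F_j$, we take the path to it from the root of its piece. These paths cost at most $2\Delta|F_{j+1}|$.
\item We take all spines of final pieces. In pieces with several exits they cost at most $16RN_{j+1}$ in total. In a final piece with one exit, the spine costs at most $8R\le t(P)$.
\end{enumerate}
Suppose that a heavy link of $F_j$ covers an edge of a piece $P$. The relevant leg ends in $P$ or passes through an exit of $P$. So the edge lies on a path of the second or third kind, or on the spine of a relay whose exit is covered by $F_{j+1}$.

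Apply Lemma~\ref{compress} to every piece, regarding the spines of these relays as covered. The resulting weights add up to at least
\[
\opt(W_j)+B_j+\sum\big(b'(P)-b(P)\big),
\]
where the sum is over the relays whose exit is not covered by $F_{j+1}$. Up to the stated error, they are paid for by the light links of $F_j$ that cover no cut edge, and by the penalties that $F_j$ pays inside pieces.

It remains to pay for the other terms of $V_{j+1}$. Let $e$ be a cut edge not covered by $F_{j+1}$. Either $F_j$ pays $p(e)\ge\bar p(e)$, or a light link of $F_j$ covers $e$ and $\bar p(e)$ is charged to $X_j$. Finally, the weight of each link of $F_{j+1}$ grows by at most $9R$.
\end{proof}

\begin{lemma}\label{lowest}
$\theta_{j+1}N_{j+1}\le2\theta_{j+1}|F_{j+1}|+4Y_j/k$.
\end{lemma}

\begin{proof}
We first show by induction that $p_j(e)\le9\theta_j$ whenever $F_j$ does not cover $e$. For $j=0$ this penalty is zero. If $F_{j+1}$ does not cover a cut edge $e$, then either a light link covers it or $p_j(e)\le9\theta_j$. In both cases $\bar p(e)\le\theta_{j+1}$, and so $p_{j+1}(e)\le9\theta_{j+1}$.

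It follows that every hard edge is covered by $F_{j+1}$. The lowest cut edges are pairwise unrelated, so at most $2|F_{j+1}|$ of them are hard. Below each of the others there is a final piece. Links of $W_j$ never join different pieces, so by Lemma~\ref{pieces}(c) each such piece contributes at least $k\theta_{j+1}/4$ to $Y_j$.
\end{proof}

\begin{lemma}\label{total}
We have $j^*=O(\log n)$, and $S=V_{j^*}+\sum_{j<j^*}(B_j+Y_j)$ satisfies $\E S\le(1+O(1/k))\,\OPT$.
\end{lemma}

\begin{proof}
Summing Lemma~\ref{level} over the levels and applying Lemma~\ref{lowest} gives
\begin{equation}\label{eq:sum}
S\le\OPT+O\Big(\sum\nolimits_jX_j+k\sum\nolimits_j\theta_j|F_j|+S/k\Big).
\end{equation}
Consider a link of original weight $w\ge1$. While it is present, $w\le w_j\le w+9(\theta_1+\dots+\theta_j)\le w+10\theta_j$. If it is heavy at level $j$, then $w>\theta_{j+1}-10\theta_j\ge\theta_{j+1}/2$. So presence in $\I_j$ implies $\theta_j\le2w$ and $w_j\le21w$. In particular, $j^*=O(\log n)$.

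Any given power of two occurs among the $\theta_j$ with probability at most $1/k^2$. The powers of two up to $2w$ sum to at most $4w$. Hence a link of the optimal solution contributes at most $4w/k$ in expectation to $k\sum_j\theta_j|F_j|$.

The link is light at exactly one level $j$, and there $\theta_{j+1}\ge w$. Given $\xi$, Lemma~\ref{pieces}(a) bounds its expected contribution to $X_j$ by $4w_j^2/\theta_{j+1}=O(w^2/\theta_{j+1})$. Summing over the powers of two that are at least $w$ gives $O(w/k^2)$ in expectation. The lemma follows from~\eqref{eq:sum} when $k$ is large.
\end{proof}

\subsection{Time analysis}\label{sec:time}

From now on $k$ is a constant, and so are $R$ and $\Delta$.

\begin{lemma}\label{time}
Building one level, and translating solutions back through it, takes $O(\log^2n)$ steps.
\end{lemma}

\begin{proof}
All finite costs are polynomially bounded multiples of $\theta_0$, and in sums we count infinite penalties separately. So all numbers have $O(\log n)$ bits. We again use units of $\theta_j$.

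\emph{Distances.} For each $\omega\le R$, every vertex $v$ learns the smallest apex depth $a_\omega(v)$ among links of weight at most $\omega$ with an endpoint in the subtree of $v$. It also learns the total penalty on its root path. For a proper ancestor $u$ of $v$ and an integer $\omega$, we have $\spn([u,v])\le\omega$ exactly when $a_{\min\{\omega,R\}}(v)$ is at most the depth of $u$, or $p([u,v])\le\omega$. Each condition compares a number known to $u$ with a number known to $v$.

So, given a set of sources, in $O(1)$ steps every vertex learns whether it is joined to a source above it, in its part, by a path with $\spn\le\omega$. The same holds for sources below it. Iterating over the distances $0,\dots,\Delta$ gives a \emph{search} of $O(1)$ steps. It tells every vertex its distance from the nearest source strictly above it, or strictly below it, if this distance is at most $\Delta$.

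\emph{Pieces and gadgets.} The construction of Lemma~\ref{centers} needs $O(\log^2n)$ searches, and one more evaluates~\eqref{eq:cut}. Tall edges, exits, tips, cores, regions and terminals are found by $O(1)$ ancestor and descendant aggregations. A relay is one part. For a region of a final piece, the part consists of its vertices below the top edge, and the lower end of this edge simulates the root. Each part lists its $O(1)$ terminals and segments by repeated minima.

For each terminal $s$, a search gives $d(u,s)$ to all ancestors $u$ of $s$ in the region. A minimum over ancestors then gives $d(x\wedge s,s)$ to every vertex $x$ of the region. Neighbors exchange these values. The weight of each inner link is now one minimum over the part, and the cross links are stored as Section~\ref{sec:wide} requires. The values $b(P)$ and $b'(P)$ are computed locally, and $\bar p(e)$ is read from the numbers $a_\omega$.

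\emph{Translating back.} Besides links that are named explicitly, we must cover some cut edges and some vertical paths with $d\le\Delta$. Each path of a core forms its own part. In a region, all the paths end at terminals, and for each terminal it suffices to cover the longest one. Retracing a search splits a path into $O(1)$ subpaths. Each of them, like each cut edge, is paid for by penalties or by the link attaining $a_\omega(v)$ at its lower end $v$.

Break ties in $a_\omega$ by the identifiers of the endpoint and the link. For fixed $\omega$, the vertices with the same minimizer then form a vertical path that ends at this endpoint. These paths are disjoint, so one step for each $\omega$ informs all chosen links.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduction}]
Take $k=\Theta(1/\eps)$ and $K=3\Delta$. Build all levels, and run the given algorithm on every $W_j$. The only solution of $\I_{j^*}$ is the empty set, and its cost is $V_{j^*}$. Applying Lemma~\ref{expand} repeatedly gives a solution of $\I_0$ of expected cost at most $\alpha\,\E S$, which is at most $(1+\eps)\alpha\,\OPT$ by Lemma~\ref{total}. Its cost is finite, so together with the links of weight zero it covers $T$. By Lemma~\ref{time}, the reduction takes $O(\log^3n)$ steps, and Lemma~\ref{steps} and the remark after it give the round bound.
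\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\eqref{eq:count}, Theorem~\ref{wide} has expected ratio at most $1.4759+2\eps$ on every $W_j$. For a small enough constant $\eps$, the reduction therefore gives a solution of expected weight at most $1.47595\,\OPT$. By Markov's inequality, its weight is at most $1.476\,\OPT$ with constant probability. We repeat $O(\log n)$ times and keep the lightest solution. This takes $O(\log^4n)$ steps, and the round bounds follow as before.
\end{proof}

\section{Applications}\label{sec:app}

The first two applications use the reductions from~\cite{CD}.

\medskip
\noindent\textbf{Minimum Weight 2-Edge-Connected Spanning Subgraph.} The previous ratio in $\tO(D+\sqrt n)$ rounds was $5+\eps$~\cite{DG}. Ratio $3$ was known with a running time linear in the height of the MST~\cite{CD}.

\begin{theorem}
A $2.476$-approximation for weighted 2-ECSS can be computed with high probability in $\tO(D+\sqrt n)$ rounds.
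\end{theorem}

\begin{proof}
Compute an MST~\cite{KP} and augment it by Theorem~\ref{main}. An optimal 2-ECSS contains a spanning tree, and its edges outside the MST cover the MST. So its weight is at least that of the MST, and at least that of an optimal augmentation.
\end{proof}

\noindent\textbf{Increasing the Edge-Connectivity from 1 to 2.} Given a connected spanning subgraph $H$, find a spanning tree of $H$ by one MST computation, give the edges of $H$ weight zero, and apply Theorem~\ref{main}. In $\tO(D+\sqrt n)$ rounds, this gives a $1.476$-approximation for making $H$ 2-edge-connected, whatever the diameter of $H$ is.

\medskip
\noindent\textbf{A Sequential Algorithm.} One processor can simulate a step in $O(|E|)$ time, because all local computations concern objects of constant size. This gives the following.

\begin{theorem}
A $1.476$-approximation for weighted TAP can be computed with high probability in $O(|E|\log^4n)$ time.
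\end{theorem}

\section{Discussion}\label{sec:disc}

We do not claim that $1.476$ is optimal, and it remains above the sequential ratios known for unit weights. By Theorem~\ref{reduction}, any further improvement only has to handle gadgets of constant size with bounded weights.

Two questions concern the distributed setting itself. The first is whether a ratio below 2 can be reached deterministically in $\tO(D+\sqrt n)$ rounds. One obstacle is that the quality of a radius $\rho$ is measured against an unknown optimal solution. The second is whether weighted 2-ECSS has a $(2+\eps)$-approximation in this many rounds. This seems to require an approach other than augmenting an MST.

\end{document}
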